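\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}[subsection]
\newtheorem{cor}[prp]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prp]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Prj}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\Oc}{\mathcal O}
\newcommand{\bI}{\mathbf I}
\newcommand{\Ha}{H_{\rm amb}}
\newcommand{\Hr}{H_{\rm res}}
\newcommand{\HCR}{H_{\rm CR}}
\newcommand{\PV}{\mathrm{PV}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\age}{\mathrm{age}}

\title{Generalized periods of toric complete intersections\\ and mirror symmetry}
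\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barannikov expressed the rational Gromov--Witten invariants of a Calabi--Yau complete intersection in projective space through the generalized periods of its mirror. We extend his theorem to Batyrev--Borisov pairs of dimension $n\ge3$, with orbifolds allowed on both sides.

For every such pair the ambient part of the big quantum cohomology is identified with a Frobenius submanifold of the extended moduli space of the mirror. The two Frobenius manifolds are identified entirely when the mirror is smooth and the non-ambient classes have the middle degree. This includes orbifolds whose cohomology is not generated by divisors and middle classes, where reconstruction from the classical periods is not available.

The main tool is a formula for generalized periods in terms of residues of rational forms.
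\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the comparison of the big quantum cohomology of a Calabi--Yau variety $Y$ with the Frobenius manifold carried by the extended moduli space of its mirror $X$.

The predictions of \cite{cogp} and their generalizations, proved by Givental \cite{g}, involve the classical periods of $X$. These govern the quantum product at the points of $H^2(Y)$. In dimensions $n>3$ the Gromov--Witten potential depends on further variables. To account for them Barannikov \cite{b1,b2} introduced generalized periods, defined on the moduli space of \cite{bk}, whose tangent space is $\bigoplus H^q(X,\Lambda^pT_X)$. He conjectured that they determine the whole potential of $Y$, and proved this for complete intersections in projective space. His proof recovers both potentials from the classical periods by the reconstruction argument of \cite{km}. It depends on the fact that the cohomology is generated by $H^2$, apart from classes of the middle degree. Hertling and Manin \cite{hm} later put this method in a general form.

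The classical comparison has since been carried much further. Iritani \cite{i} identified the ambient variation of Hodge structure of a Calabi--Yau hypersurface in a toric orbifold with the residual variation of its mirror. He also obtained identities between periods for complete intersections. For complete intersections in toric manifolds the ambient quantum $D$-module is described in \cite{mm,rs}. Coates, Corti, Iritani and Tseng \cite{ccit1,ccit2} computed ambient invariants of orbifolds by hypergeometric series. Ganatra and Sheridan \cite{gs} showed that the big quantum cohomology can be extracted from the Fukaya category for the mirror pairs of \cite{ss,ghhps}, and obtained the classical comparison from homological mirror symmetry. To our knowledge, the identification with generalized periods has not been established for general toric complete intersections.

Let $(X,Y)$ be a Batyrev--Borisov pair of dimension $n\geq3$. Both varieties are in general orbifolds. We prove the following.
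\begin{itemize}
\item Without further hypotheses, the big quantum cohomology of $Y$, restricted to the classes coming from the ambient toric orbifold, is a Frobenius submanifold of the extended moduli space of $X$ (Theorem \ref{th:amb}). Twisted sectors of any age are included.
\item If $X$ is smooth and the remaining classes of $Y$ have degree $n$, the two Frobenius manifolds are isomorphic (Theorem \ref{th:full}).
\end{itemize}
The second statement contains the case of projective space. It applies to ample complete intersections in any smooth toric Fano variety, placed on either side of the mirror, provided $X$ is smooth. It also applies to the hypersurfaces in $\Prj(1^{2k},2^m)$, for which reconstruction from $H^2$ cannot be used.

We do not prove the conjecture for all Batyrev--Borisov pairs. When $Y$ has non-ambient classes outside the middle degree, the dependence of the potential on these classes is left open here.

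In section \ref{s:gp} we recall the generalized periods and give a criterion for comparing two functions of this kind.

In section \ref{s:res} we compute generalized periods directly, instead of reconstructing them. An explicit series of residues is shown to come from a solution of the Maurer--Cartan equation on $X$ (Theorem \ref{th:res}). The series is the formal Laplace transform suggested by the Cayley trick. Related Landau--Ginzburg descriptions of the primitive cohomology are studied in \cite{fly,lpy}. The last step of our proof is the familiar passage to an effective action.

In section \ref{s:bb} we set up the mirror pairs and relate residues to hypergeometric series. The $D$-module used there is due to Batyrev \cite{ba} and Borisov--Horja \cite{bh}.

The mirror theorems are proved in section \ref{s:ms}. We also determine there a natural filtration $W$ with respect to which the periods are normalized. It is the limiting weight filtration, as in \cite{b1}, when $Y$ is a manifold or satisfies the hard Lefschetz condition. An example shows that for other orbifolds the weight filtration may be unusable.

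By an orbifold we mean a smooth Deligne--Mumford stack over $\C$ with projective coarse space. Cohomology has complex coefficients. For a cohomology class, $\deg$ denotes half of its real degree, so the middle degree is $\deg=n/2$. We use multi-index notation, with $|k|=\sum k_j$.

\section{Generalized periods}\label{s:gp}

This section collects the formal properties shared by generalized periods and by the $J$-function of Gromov--Witten theory. The comparison criterion is a form of the Birkhoff factorization used in \cite{b2,cg}.

\subsection{Period functions}

Let $H$ be a finite-dimensional super vector space and $\cH=H((\hbar))$. Let $\cH_-\subset\cH$ be a $\C[\hbar^{-1}]$-submodule such that $G=\hbar\cH_-/\cH_-$ is finite-dimensional. Choose a basis $e_\alpha$ of $G$, containing an element $e_0$, and let $\tau^\alpha$ be the dual coordinates.

A \emph{period function} is a formal series $J(\tau)$ with coefficients in $\hbar\cH_-$ such that
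\begin{gather}
J(\tau)\equiv J(0)+\hbar^{-1}\tau \pmod{\hbar^{-1}\cH_-},\label{eq:J1}\\
\hbar\p_0J=J,\qquad \hbar\,\p_\alpha\p_\beta J=\sum_\delta A_{\alpha\beta}^\delta(\tau)\,\p_\delta J,\label{eq:J2}
\end{gather}
where the $A_{\alpha\beta}^\delta$ do not depend on $\hbar$. We require also that the $\C[[\hbar]]$-span $E_\tau$ of the elements $\hbar\p_\alpha J(\tau)$ be complementary to $\cH_-$. It suffices to check this at $\tau=0$.

The $A_{\alpha\beta}^\delta(\tau)$ define a product on $G=E_\tau/\hbar E_\tau$ with unit $e_0$. Notice that $J(\tau)$ is the only element of $E_\tau$ congruent to $J(0)$ modulo $\cH_-$.

Let $t=(t_s)_{s\in S}$ be even variables and $\Pi(t)\in\cH[[t]]$. We say that $\Pi$ is \emph{carried by $J$} along a formal map $\tau(t)$ if
\[
\tau(0)=0,\qquad \Pi(0)=J(0),\qquad \Pi(t)\in E_{\tau(t)} .
\]
Here the span is taken over $\C[[\hbar,t]]$. In this situation we put $x_s=\p\tau/\p t_s(0)\in G$.

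\begin{prp}\label{pr:alg}
For $m\in\N^S$ the derivative $(\hbar\p_t)^m\Pi$ lies in $E_{\tau(t)}$. At $t=0$ its class in $E_0/\hbar E_0=G$ is the product $\prod_s x_s^{m_s}$.
\end{prp}
\begin{proof}
Write $\Pi=\sum p^\alpha\,(\hbar\p_\alpha J)(\tau(t))$. By (\ref{eq:J2}), the operator $\hbar\,\p/\p t_s$ acts on the vector $p$ as $\hbar\,\p/\p t_s$ plus multiplication by $\p\tau/\p t_s$. At $t=0$ we have $p=e_0$.
\end{proof}

\begin{prp}\label{pr:comp}
Let $J$ and $J'$ be period functions with values in $\cH$ and in a $\C((\hbar))$-subspace $\cH'\subset\cH$ respectively, with $\cH'_-=\cH_-\cap\cH'$. Suppose that a series $\Pi$ is carried by both, along $\tau(t)$ and $\tau'(t)$, and that the vectors $x'_s$ span $G'$.

Then $J'=J|_{G'}$. At the points of $G'$ the subspace $G'\subset G$ is closed under the product of $J$, and the two products on it coincide.
\end{prp}
\begin{proof}
Setting some variables to zero, we may assume that the $x'_s$ form a basis. Then $\tau'(t)$ is invertible. By Proposition \ref{pr:alg} and Nakayama's lemma the elements $\hbar\,\p\Pi/\p t_s$ generate $E'_{\tau'(t)}$. Hence $E'_{\tau'(t)}\subset E_{\tau(t)}$.

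The element $J'(\tau'(t))$ therefore lies in $E_{\tau(t)}$. It is congruent to $J'(0)=J(0)$ modulo $\cH_-$, so it equals $J(\tau(t))$. Now (\ref{eq:J1}) gives $\tau'(t)=\tau(t)$. The last assertion follows from (\ref{eq:J2}).
\end{proof}

\subsection{The extended moduli space}\label{ss:ext}

Let $X$ be a connected orbifold of dimension $n$ with a nowhere vanishing holomorphic $n$-form $\Omega$. Put $\PV=\bigoplus\Omega^{0,q}(X,\Lambda^pT_X)$, and define $\Delta$ by $(\Delta\alpha)\vdash\Omega=\p(\alpha\vdash\Omega)$. The map
\[
\kappa(\alpha)=\hbar^p\,\alpha\vdash\Omega,\qquad \alpha\in\Omega^{0,q}(X,\Lambda^pT_X),
\]
transforms $\db+\hbar\Delta$ into the de Rham differential. For even $\gamma$ one has
\begin{equation}\label{eq:mc}
(\db+\hbar\Delta)e^{\gamma/\hbar}=\hbar^{-1}\bigl(\db\gamma+\hbar\Delta\gamma+\tfrac12[\gamma,\gamma]\bigr)e^{\gamma/\hbar}.
\end{equation}

Let $W$ be an increasing filtration on each $H^m(X)$. It is \emph{complementary} to the Hodge filtration if $F^p\oplus W_{p-1}=H^m(X)$ for all $p$. It is \emph{isotropic} if $W_p$ and $W_{p'}$ are orthogonal for the Poincar\'e pairing whenever $p+p'<n$. An example with both properties is $W_p=\bar F^{m-p}$. Our indices differ from those of \cite{b1} by a shift depending on $m$.

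Given such a $W$, put
\[
\cH=H^*(X)((\hbar)),\qquad \cH_-=\sum_p\hbar^{n-p-1}W_p[\hbar^{-1}].
\]
Then $G=\Gr\,W\simeq\bigoplus H^q(X,\Lambda^pT_X)$. We give the summand $H^q(X,\Lambda^pT_X)$ the degree $(p+q)/2$.

We use the following results of \cite[\S4.2, \S5]{b1}; see also \cite{b2}. Their proofs rest on the $\p\db$-lemma and Serre duality, and apply unchanged to orbifolds.
\begin{enumerate}
\item There is a solution $\gamma^W(\tau,\hbar)$, $\tau\in G$, of the Maurer--Cartan equation in $(\PV[[\hbar]],\db+\hbar\Delta)$ which is versal over $\C[[\hbar]]$ and for which
\[
J^W(\tau)=\bigl[\kappa(e^{\gamma^W/\hbar})\bigr]
\]
is a period function. Gauge equivalent solutions give the same cohomology class.
\item One has $J^W(0)=[\Omega]$ and $E_0=\sum_p\hbar^{n-p}F^p[[\hbar]]$. The product at $\tau=0$ is the exterior product.
\item The product and a constant metric make $G$ a formal Frobenius manifold $\cM^W(X)$. On each bigraded component the metric is the Poincar\'e pairing up to sign.
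\item A Taylor coefficient $\langle e_{\alpha_1},\dots,e_{\alpha_k}\rangle$, $k\ge3$, of the potential vanishes unless
\begin{equation}\label{eq:deg}
\sum_i(\deg e_{\alpha_i}-1)=n-3 .
\end{equation}
\end{enumerate}
The components of $J^W$ are the generalized periods.

\begin{prp}\label{pr:mc}
Let $\gamma\in\PV[[\hbar,t]]$ be even and vanish at $t=0$. If $\kappa(e^{\gamma/\hbar})$ is closed, its cohomology class is carried by $J^W$.
\end{prp}
\begin{proof}
By (\ref{eq:mc}), $\gamma$ solves the Maurer--Cartan equation. By versality it is gauge equivalent to $\gamma^W(\tau(t)+\hbar\sigma(t,\hbar),\hbar)$, where $\tau$ and $\sigma$ vanish at $t=0$ and $\sigma$ is a power series in $\hbar$. The class in question is thus
\[
J^W(\tau+\hbar\sigma)=\sum_m\frac{\sigma^m}{m!}\,\bigl((\hbar\p_\tau)^mJ^W\bigr)(\tau(t)).
\]
Every term lies in $E_{\tau(t)}$ by (\ref{eq:J2}).
\end{proof}

\section{Generalized periods and residues}\label{s:res}

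We now construct solutions of the Maurer--Cartan equation whose periods can be written in closed form.

\subsection{The residue series}

Let $Z$ be a toric orbifold of dimension $n+r$. Let $M_1,\dots,M_r$ be line bundles and $\nu$ a trivialization of $K_Z\otimes M_1\otimes\dots\otimes M_r$. Let $g_j\in H^0(Z,M_j)$ define smooth divisors $X_j$ meeting transversally, and assume that $X=\bigcap X_j$ is connected.

For $k\in\N^r$ and $\phi\in H^0(Z,M^k)$ put
\[
\omega(\phi)=\Res\ \frac{k_1!\cdots k_r!\ \phi\,\nu}{g_1^{k_1+1}\cdots g_r^{k_r+1}}\ \in H^n(X).
\]
Here $\Res$ is the iterated Leray residue. The class $\omega(1)$ is that of a holomorphic volume form $\Omega$.

\begin{thm}\label{th:res}
Let $\phi_s\in H^0(Z,M^{k_s})$, $s\in S$, be a finite family of sections. The series
\begin{equation}\label{eq:Pi}
\Pi(t)=\sum_{m\in\N^S}\frac{t^m}{m!}\ \hbar^{\sum_s m_s(|k_s|-1)}\ \omega\Bigl(\prod_s\phi_s^{m_s}\Bigr)
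\end{equation}
is the class of $\kappa(e^{\gamma/\hbar})$ for an even $\gamma\in\PV[\hbar][[t]]$ vanishing at $t=0$. In particular $\Pi$ is carried by $J^W$ for every $W$ as in \S\ref{ss:ext}.
\end{thm}

\subsection{Proof of Theorem \ref{th:res}}

\subsubsection*{A retraction with holomorphic fibres}

Write $Z$ as a quotient of an open subset of a Hermitian vector space by a diagonalizable group. Equivalently, $Z$ is the quotient of a level set of the moment map by the maximal compact subgroup. Let $\tilde X$ be the preimage of $X$ in the vector space.

To a point $\tilde x$ of $\tilde X$ on the level set and a small vector $v\perp T_{\tilde x}\tilde X$, assign the image of $\tilde x+v$ in $Z$. This is invariant under the compact group. It defines a smooth map from a neighbourhood of the zero section of the normal bundle of $X$ to $Z$. The map is holomorphic on each fibre and is a diffeomorphism near the zero section. We obtain a smooth retraction $\pi$ of a neighbourhood of $X$ onto $X$ whose fibres are complex submanifolds.

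\subsubsection*{Forms representing the residues}

Work in an orbifold chart and trivialize the $M_j$. Then $u_j=g_j$ are functions. Complete them to holomorphic coordinates $(u,w)$ on $Z$, and let $x=w\circ\pi$. In the smooth coordinates $(u,x)$ the functions $w^i(x,u)$ are holomorphic in $u$, and $w(x,0)=x$.

Consequently
\[
\nu=du_1\wedge\dots\wedge du_r\wedge\sigma(u),
\]
where $\sigma(u)$ is a function times $d_xw^1\wedge\dots\wedge d_xw^n$. It is a decomposable $n$-form on $X$, holomorphic in $u$, with $\sigma(0)=\Omega$. We can therefore write
\[
\sigma(u)=\bigl(h(u)\,e^{\beta(u)}\bigr)\vdash\Omega=\kappa\bigl(h(u)\,e^{\beta(u)/\hbar}\bigr).
\]
Here $h(u)$ is a function on $X$ and $\beta(u)$ is a $(0,1)$-form with values in $T_X$. Both are holomorphic in $u$, and $h(0)=1$, $\beta(0)=0$.

The residue is $(2\pi i)^{-r}$ times the integral along the fibres of $\pi$ over the tube $\{\|g_j\|=\varepsilon\}$. This integral is a closed form defined on all of $X$. By Cauchy's formula the form representing $\omega(\phi)$ is given in our chart by
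\begin{equation}\label{eq:cauchy}
\p_u^k\bigl(\phi(x,u)\,\sigma(u)\bigr)\big|_{u=0}.
\end{equation}

\subsubsection*{The effective action}

Introduce variables $y_1,\dots,y_r$ and put
\[
\cS=\sum_s t_s\,\phi_s(x,u)\,y^{k_s}+\beta(u)+\hbar\log h(u),\qquad
\mathcal D=\sum_j\p_{u_j}\p_{y_j}.
\]
All coefficients lie in the even part of $\PV$ over the chart, which is a commutative ring. For any $\psi(u)$ one has
\[
e^{\hbar\mathcal D}\bigl(y^k\psi(u)\bigr)\big|_{u=y=0}=\hbar^{|k|}\,\p_u^k\psi(0).
\]
By (\ref{eq:cauchy}), the series $\Pi$ is thus represented by the closed form $\kappa(\Psi)$, where $\Psi$ is a global element of $\PV[\hbar^{\pm1}][[t]]$ given locally by
\[
\Psi=e^{\hbar\mathcal D}e^{\cS/\hbar}\big|_{u=y=0}.
\]
We have $\Psi=1$ at $t=0$, so $\gamma=\hbar\log\Psi$ is globally defined. It remains to show that $\gamma$ contains no negative powers of $\hbar$.

Define $\cS_\lambda$ by $e^{\cS_\lambda/\hbar}=e^{\lambda\hbar\mathcal D}e^{\cS/\hbar}$, with $\cS_\lambda=\cS$ at $t=0$. Each coefficient of $e^{\cS/\hbar}$ as a series in $t$ is polynomial in $y$. Hence each coefficient of $\cS_\lambda$ is polynomial in $\lambda$. Differentiating the definition gives
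\[
\p_\lambda\cS_\lambda=\sum_j\p_{u_j}\cS_\lambda\cdot\p_{y_j}\cS_\lambda+\hbar\,\mathcal D\cS_\lambda .
\]
Since $\cS_0=\cS$ has no negative powers of $\hbar$, induction on the power of $\lambda$ shows that $\cS_\lambda$ has none. Finally $\gamma=\cS_1|_{u=y=0}$. The last assertion of the theorem follows from Proposition \ref{pr:mc}. \qed

\section{Batyrev--Borisov pairs}\label{s:bb}

In this section we describe the classes to be compared and construct a linear map between them.

\subsection{The two families}

Let $N$ be a lattice of rank $n+r$, with $n\geq3$. Let $\nabla_1,\dots,\nabla_r\subset N_{\mathbb R}$ be a nef partition \cite{bb1}. These are lattice polytopes containing $0$ such that both $\nabla=\mathrm{conv}\bigcup\nabla_j$ and $\nabla_1+\dots+\nabla_r$ are reflexive.

The set $A$ of nonzero lattice points of $\nabla$ is the disjoint union of the sets $A_j=A\cap\nabla_j$. There are convex integral functions $\varphi_j$, linear on the cones over the faces of $\nabla$, with $\varphi_j=1$ on $A_j$ and $\varphi_j=0$ on $A\setminus A_j$.

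\subsubsection*{The variety $Y$}

Choose a projective simplicial fan $\Sigma$ with rays $A$ refining the fan over the faces of $\nabla$. Let $P$ be the corresponding toric orbifold and $D_\rho$, $\rho\in A$, its divisors. The classes $L_j=\sum_{\rho\in A_j}D_\rho$ are those of globally generated line bundles pulled back from the coarse space. Let $\iota:Y\to P$ be a general complete intersection of $L_1,\dots,L_r$.

The sectors $P_w$ of $P$ are indexed by the box elements. These are the lattice points $w=\sum w_\rho\rho$, where $\rho$ runs over the rays of a cone and $0\le w_\rho<1$. We write $\mathbf 1_w$ for the unit of $P_w$ and $\hat w$ for the inverse sector. The age $\sum w_\rho$ is an integer. It is at least $2$ for $w\ne0$, because all nonzero lattice points of $\nabla$ are rays. The sectors of $Y$ are the intersections $Y_w=Y\cap P_w$.

\subsubsection*{The variety $X$}

Let $Z$ be a toric orbifold obtained in the same way from the polar polytope of $\nabla_1+\dots+\nabla_r$. The polytopes $\nabla_j$ define globally generated line bundles $M_j$ on $Z$ with product $K_Z^{-1}$. For $a\in(\C^*)^A$ let $X=X_a\subset Z$ be cut out by the sections
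\[
g_j=1-\sum_{\rho\in A_j}a_\rho x^\rho .
\]
We take $\nu=dx/x$, the invariant form on the torus. Call $a$ \emph{regular} if the divisors $X_j$ are smooth and, together with the toric boundary $B$ of $Z$, have normal crossings. By Bertini's theorem regular points form a dense Zariski open set. We assume throughout that $X$ and $Y$ are nonempty and connected.

\subsubsection*{The semigroup $C$}

Put
\[
C=\{c=(v,k)\in N\times\Z^r:\ k_j\ge\varphi_j(v)\ \text{for all }j\},\qquad |c|=|k| .
\]
It contains the vectors $\epsilon_j=(0,\text{$j$-th basis vector})$ and $\hat\rho=(\rho,0)+\epsilon_j$ for $\rho\in A_j$. These generate $C$ as a real cone. Hence $(v,k)\in C$ means that $k\ge0$ and $v\in\sum k_j\nabla_j$. In other words, the monomials $x^v$ with $(v,k)\in C$ form a basis of $H^0(Z,M^k)$. We also put $\epsilon=\sum\epsilon_j$.

\subsection{Ambient classes}

Let $\Ha=\iota^*\HCR^*(P)\subset\HCR^*(Y)$. The next fact is known for hypersurfaces (see \cite{m}); we include a proof in the generality we need.

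\begin{prp}\label{pr:amb}
For $x\in\HCR^*(P)$ one has $\iota^*x=0$ if and only if $L_1\cdots L_r\,x=0$. The Poincar\'e pairing is nondegenerate on $\Ha$.
\end{prp}
\begin{proof}
We argue one sector at a time and one equation at a time. It suffices to treat an orbifold $P'$, a morphism $P'\to\Prj^m$, and the preimage of a general hyperplane $\Lambda$. We must show that restriction to this preimage has the same kernel as multiplication by the hyperplane class $L$.

By the decomposition theorem \cite{bbd}, it is enough to show this for $H^k(\Prj^m,K)$, where $K$ is a pure perverse summand of the direct image. Multiplication by $L$ is restriction followed by the Gysin map. For $k<0$ it is injective by the hard Lefschetz theorem, so both kernels vanish. For $k\ge0$ the Gysin map $H^k(\Lambda,K|_\Lambda)\to H^{k+2}(\Prj^m,K)$ is injective, since $H^{k+1}(\Prj^m\setminus\Lambda,K)=0$ by Artin's theorem. The two kernels again agree.

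If $\iota^*x$ is orthogonal to $\Ha$, then $L_1\cdots L_r\,x=0$ by Poincar\'e duality on $P$. Hence $\iota^*x=0$.
\end{proof}

\subsection{Residual classes}

For regular $a$ and $c=(v,k)\in C$ put $\omega_c=\omega(x^v)$, where $x^v$ is regarded as a section of $M^k$. Let $\Hr\subset H^n(X_a)$ be the span of these classes. Directly from the definition,
\begin{equation}\label{eq:om}
\frac{\p\omega_c}{\p a_\rho}=\omega_{c+\hat\rho},\qquad
\omega_{c+\epsilon_j}=(k_j+1)\,\omega_c+\sum_{\rho\in A_j}a_\rho\,\omega_{c+\hat\rho}.
\end{equation}

\begin{prp}\label{pr:hodge}
The spaces $\Hr$ form a rational subvariation of Hodge structure consisting of primitive classes. The subspace $F^{n-m}\Hr$ is spanned by the $\omega_c$ with $|c|\le m$.
\end{prp}
\begin{proof}
Let $X'=\bigcup X_j$ and $U=Z\setminus X'$. The group $H^{n+r}(U,B\cap U)$, with its Hodge filtration, is computed by the complex $\Omega^\bullet_Z(\log(B+X'))(-B)$ with the stupid filtration.

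This complex is filtered quasi-isomorphic to $\Omega_Z^\bullet(\log B)(-B)(*X')$ with the filtration by the order of pole. The $p$-th step of the latter filtration has in degree $q$ the sheaf
\begin{equation}\label{eq:pole}
\sum_{k\ge0,\ |k|\le q-p}\Omega_Z^q(\log B)\Bigl(-B+\sum_j(k_j+1)X_j\Bigr).
\end{equation}
Indeed, this is \cite[3.1.11]{d} applied to $Z$ and to the strata of $B$, whose de Rham complexes resolve $\Omega^\bullet_Z(\log B)(-B)$.

The bundle $\Omega^q_Z(\log B)$ is trivial and $\Oc(-B)=K_Z$. So each summand in (\ref{eq:pole}) is a direct sum of copies of the nef bundle $M^k$, and has no higher cohomology. Intersections of these summands are of the same form. They generate a distributive lattice, being given by monomials in the regular sequence $g_1,\dots,g_r$. The Mayer--Vietoris resolution then shows that (\ref{eq:pole}) is acyclic, and that its sections are sums of sections of the summands.

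It follows that $F^{n+r-m}H^{n+r}(U,B\cap U)$ is spanned by the forms $x^v\nu/\prod g_j^{k_j+1}$ with $(v,k)\in C$ and $|k|\le m$. The residue
\[
H^{n+r}(U,B\cap U)\to H^n(X,B\cap X)(-r)\to H^n(X)(-r)
\]
is a morphism of mixed Hodge structures, hence strict, and is flat in $a$. Its image is $\Hr$, which therefore is a subvariation with the stated filtration. The classes of $\Hr$ restrict to zero on each component of $B\cap X$. As $B$ supports an ample divisor, they are primitive.
\end{proof}

In particular the Poincar\'e pairing is nondegenerate on $\Hr$. We obtain a decomposition of variations $H^*(X)=\Hr\oplus\Hr^\perp$.

Let $Q_a$ be the vector space with generators $[c]$, $c=(v,k)\in C$, and relations
\begin{equation}\label{eq:Q}
[c+\epsilon_j]=k_j[c]+\sum_{\rho\in A_j}a_\rho[c+\hat\rho],\qquad
\chi(v)[c]+\sum_{\rho\in A}\chi(\rho)\,a_\rho[c+\hat\rho]=0,
\end{equation}
where $\chi$ runs over the dual lattice of $N$.

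\begin{prp}\label{pr:dwork}
There is a linear map $\Hr\to Q_a$ sending $\omega_c$ to $[c+\epsilon]$.
\end{prp}
\begin{proof}
Let $V$ be the total space of $\bigoplus M_j^{-1}$, with fibre coordinates $y_j$. Consider the algebraic de Rham complex of $V$ with differential $d-d(\sum y_jg_j)\wedge$.

Its cohomology along the fibres is concentrated in degree $r$. There it is identified with the local cohomology module $\mathcal H^r_X(\Oc_Z)$ by $y^k\,dy\mapsto k!/\prod g_j^{k_j+1}$. This is Dwork's isomorphism \cite{dmss}. Thus the hypercohomology in degree $n+2r$ is $H^{n+2r}_X(Z)\simeq H^n(X)$. Up to a fixed nonzero constant, $\omega_c$ corresponds to the class of $x^vy^k\,\nu\wedge dy$.

Now map this complex to the complex of forms with logarithmic poles along the toric boundary of $V$. The sheaves of logarithmic forms are trivial. Moreover $H^0(V,\Oc)=\C[C]$ and $H^i(V,\Oc)=\bigoplus_kH^i(Z,M^k)=0$ for $i>0$. So the top hypercohomology of the logarithmic complex is the cokernel of the last differential on global sections. With $[c]$ standing for $x^vy^k\,\nu\wedge dy/y$, this cokernel is $Q_a$. The form $x^vy^k\,\nu\wedge dy$ goes to $[c+\epsilon]$.
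\end{proof}

\subsection{Hypergeometric series}

Fix $c=(v,k)\in C$. Call $l\in\Q^A$ \emph{admissible} if $\sum l_\rho\rho=-v$ and the rays with $l_\rho\notin\N$ span a cone of $\Sigma$. For such $l$ put
\[
w(l)=\sum_\rho(\lceil l_\rho\rceil-l_\rho)\rho,\qquad d_j=k_j+\sum_{\rho\in A_j}l_\rho .
\]
Then $w(l)$ is a box element. The number $d_j$ is an integer, because $\varphi_j(w(l))$ is.

Write $v=\sum v_\rho\rho$ in terms of the rays of a cone containing $v$. The vector $d=(l_\rho+v_\rho)$ is a relation among the rays, that is, a class in $H_2(P,\Q)$. It lies in the Mori cone. To see this, represent a nef class by a nonnegative convex function vanishing on the cone attached to $l$; its pairing with $d$ is then a sum of nonnegative terms. In particular $d_j\ge L_j\cdot d\ge0$.

Define a series with values in $\HCR^*(P)$ by
\begin{equation}\label{eq:I}
I_c(a)=\sum_{l}\ \prod_{\rho}a_\rho^{l_\rho+D_\rho}\,\theta_{l_\rho}(D_\rho)\ \prod_{j}\prod_{b=1}^{d_j}(L_j+b)\ \mathbf 1_{w(l)} ,
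\end{equation}
where $l$ runs over admissible vectors and
\[
\theta_l(D)=\frac{\prod_{b\in l+\Z,\ b\le0}(D+b)}{\prod_{b\in l+\Z,\ b\le l}(D+b)} .
\]
Define $\tilde I_c$ by the same formula with $\prod_{b=0}^{d_j-1}(L_j+b)$ in place of $\prod_{b=1}^{d_j}(L_j+b)$. Then $\tilde I_{c+\epsilon}=L_1\cdots L_r\,I_c$.

We have $(D+l)\theta_l(D)=\theta_{l-1}(D)$. A term which ceases to be admissible when $l_\rho$ is lowered vanishes by the Stanley--Reisner relations. Therefore
\begin{equation}\label{eq:dI}
\p I_c/\p a_\rho=I_{c+\hat\rho},\qquad \p\tilde I_c/\p a_\rho=\tilde I_{c+\hat\rho}.
\end{equation}
The operator $a_\rho\,\p/\p a_\rho$ multiplies the $l$-th term by $l_\rho+D_\rho$, and $\sum\chi(\rho)D_\rho=0$. It follows that the $\tilde I_c$ satisfy the relations (\ref{eq:Q}), and that the $I_c$ satisfy the second relation in (\ref{eq:om}).

Up to a factor $a^{D}$ and a monomial, each series is a power series in the $a^d$. The total numbers of linear factors in the numerator and in the denominator differ by a bounded amount, so the coefficients grow at most exponentially in $d$. All the series are obtained by differential operators from the finitely many with $c=(w,\varphi(w))$, $w$ a box element. They therefore converge on a common domain
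\[
\cU=\Bigl\{a:\ -\sum_\rho\log|a_\rho|\,D_\rho\ \text{lies far inside the ample cone}\Bigr\}.
\]
We work on its universal cover, and shrink $\cU$ when necessary.

\subsubsection*{Leading terms}

For $s=(v,\varphi(v))$ the term of $I_s$ with $d=0$ is
\begin{equation}\label{eq:lead}
a^{D}\prod_\rho a_\rho^{-v_\rho}\cdot\Bigl(\prod_\rho D_\rho^{\lfloor v_\rho\rfloor}\,\mathbf 1_w+\text{terms of lower degree}\Bigr),
\end{equation}
where $w=\sum(v_\rho-\lfloor v_\rho\rfloor)\rho$. The displayed class has degree $|s|$, and these classes span $\HCR^*(P)$ \cite{bcs}.

Fix a finite set $S$ of points $(v,\varphi(v))$ for which they already span. Assume that $S$ includes all $v$ which are rays or box elements. Then $S$ and the $\epsilon_j$ generate $C$.

\begin{prp}\label{pr:mu}
For regular $a\in\cU$ there is a surjective linear map
\[
\mu:\Hr\to\Ha,\qquad \mu(\omega_c)=\iota^*I_c(a).
\]
It takes sections flat for the Gauss--Manin connection to constants.
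\end{prp}
\begin{proof}
Suppose that $\sum\lambda_c\omega_c=0$. By Proposition \ref{pr:dwork}, $\sum\lambda_c[c+\epsilon]=0$ in $Q_a$. Since the $\tilde I_c$ satisfy (\ref{eq:Q}), we get $L_1\cdots L_r\sum\lambda_cI_c=0$. By Proposition \ref{pr:amb}, $\sum\lambda_c\,\iota^*I_c=0$. So $\mu$ is well defined. It is surjective by (\ref{eq:lead}), and flat by (\ref{eq:om}) and (\ref{eq:dI}).
\end{proof}

\subsection{The Gromov--Witten side}

Let $\mathsf L(\tau,\hbar)=1+O(\hbar^{-1})$ be the standard fundamental solution of the quantum differential equation of $Y$, and $J_Y=\mathsf L^{-1}1$. We group curve classes according to their image in $H_2(P)$ and absorb the Novikov variables by the divisor equation.

The function $J_Y$ satisfies (\ref{eq:J2}) with the structure constants $C_{\alpha\beta}^\delta$ of the big quantum product. For $\tau\in\Ha$, both $\mathsf L$ and the product preserve $\Ha$ \cite[Proposition 2.4, Corollary 2.5]{i}.

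For $m\in\N^S$ put $c(m)=\sum m_ss$. Let $\hbar^{-\deg}$ act on classes of degree $i$ by $\hbar^{-i}$, and set
\begin{equation}\label{eq:bigI}
\bI(t)=\sum_{m\in\N^S}\frac{t^m}{m!}\ \hbar^{|c(m)|-|m|}\ \hbar^{-\deg}\,\iota^*I_{c(m)}(a).
\end{equation}
This series is homogeneous of degree $0$ if $\deg\hbar=1$ and $\deg t_s=1-|s|$. Its value at $t=0$ has the form
\[
\bI(0)=f(a)\bigl(1+\hbar^{-1}\tau(a)+\dots\bigr).
\]
Here $f$ tends to $1$ as all $a^d\to0$, and $\tau(a)\in\Ha$ is a divisor class. This is the classical mirror map.

\begin{prp}\label{pr:A}
For $a\in\cU$ the Taylor coefficients of $J'(\tau)=J_Y(\tau(a)+\tau)$, $\tau\in\Ha$, converge. The series $J'$ is a period function for $\cH'_-=\hbar^{-1}\Ha[\hbar^{-1}]$, and it carries $\bI/f(a)$. The corresponding vectors $x'_s$ have degree $|s|$ and span $\Ha$.
\end{prp}
\begin{proof}
Counting linear factors shows that $\hbar^{|c|}\hbar^{-\deg}I_c$ is obtained from (\ref{eq:I}) by replacing $D_\rho+b$, $L_j+b$ and $a^D$ with $D_\rho+b\hbar$, $L_j+b\hbar$ and $a^{D/\hbar}$.

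Thus, before $\iota^*$ is applied, $\hbar\bI$ is the $S$-extended $I$-function of $P$ \cite[Theorem 31]{ccit1} with the hypergeometric modification by $L_1,\dots,L_r$. The extension variable attached to $s=(v,\varphi(v))$ is $t_s\prod a_\rho^{-v_\rho}$, and $d_j$ is the degree of $L_j$ on the curve class of the term.

The mirror theorem of \cite{ccit2} applies to nef line bundles pulled back from the coarse space. It states that the equivariant version of this function lies on the Lagrangian cone of the theory of $P$ twisted by the Euler class of $\bigoplus L_j$. The cone is ruled by the subspaces $\hbar T$, where $T$ runs over its tangent spaces. So the function, divided by $\hbar$, is the inverse twisted fundamental solution at some point, applied to a vector with no negative powers of $\hbar$.

By \cite[Proposition 2.4]{i}, the twisted fundamental solution has a non-equivariant limit, which $\iota^*$ intertwines with $\mathsf L$. The point and the vector are found order by order, so they have limits as well. We obtain an identity of formal series in $t$ and the $a^d$,
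\[
\bI(t)=\mathsf L\bigl(\tau(a)+\tau'(t),\hbar\bigr)^{-1}p(t,\hbar),\qquad \tau'(0)=0,
\]
where $p$ has no negative powers of $\hbar$. By homogeneity $p(0,\hbar)=f(a)\cdot1$, and $x_s'$ has degree $|s|$.

It remains to prove convergence and the spanning property. Choose $S'\subset S$ so that the classes displayed in (\ref{eq:lead}) restrict to a basis of $\Ha$. The matrix with columns $\hbar\,\p\bI/\p t_s$, $s\in S'$, factors as $\mathsf L^{-1}\mathsf M$, with $\mathsf M$ free of negative powers of $\hbar$.

Remove the factor $a^{D/\hbar}$ and the monomials of (\ref{eq:lead}). At $t=0$ the matrix becomes a convergent series in the $a^d$ whose constant term is invertible and block triangular with respect to degree. By homogeneity, the factorization at $t=0$ is a block Gauss decomposition. Its factors thus converge, and are invertible, when the $a^d$ are small. The higher coefficients in $t$ are obtained from these by finitely many algebraic operations, so they converge on the same domain.

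At $t=0$ and $\hbar=0$ the columns of $\mathsf M$ are $f(a)x'_s$. Hence the $x'_s$, $s\in S'$, form a basis. We can therefore invert $\tau'(t)$ on $\C^{S'}$, which proves the convergence of $J'$.
\end{proof}

\section{Mirror symmetry for toric complete intersections}\label{s:ms}

Barannikov's conjecture asserts that the big quantum cohomology of $Y$ is isomorphic to $\cM^W(X)$, where $W$ is the limiting weight filtration of a maximal degeneration of $X$. We now prove the cases announced in the introduction.

Fix a regular $a\in\cU$ and take $\Omega$ with class $\omega_0/f(a)$. Let $\Pi$ be the series (\ref{eq:Pi}) for the monomials indexed by $S$. Put $\hat\mu=\hbar^{-\deg}\circ\mu$. Comparison of (\ref{eq:Pi}) with (\ref{eq:bigI}) gives
\begin{equation}\label{eq:key}
\hat\mu\,\Pi(t)=\bI(t).
\end{equation}
By Theorem \ref{th:res}, applied to $\nu/f(a)$, the series $\Pi/f(a)$ is carried by $J^W$ for any $W$ as in \S\ref{ss:ext}.

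\subsection{The classical variations of Hodge structure}

Put $E_{\rm res}=\sum_m\hbar^mF^{n-m}\Hr[[\hbar]]$. This is the intersection of $E_0$ with $\Hr((\hbar))$. Let $E'_0$ be the lattice attached to $J'$. For hypersurfaces the following statement is due to Iritani \cite{i}, by a different argument.

\begin{prp}\label{pr:iso}
The map $\mu$ is an isomorphism, and $\hat\mu(E_{\rm res})=E'_0$.
\end{prp}
\begin{proof}
We have $(\hbar\p_t)^m\Pi(0)=\hbar^{|c(m)|}\omega_{c(m)}$. These elements generate $E_{\rm res}$. This follows from Proposition \ref{pr:hodge}, since the second relation in (\ref{eq:om}) removes the $\epsilon_j$ one at a time.

By Proposition \ref{pr:alg},
\[
R=E_{\rm res}/\hbar E_{\rm res}=\Gr_F\Hr
\]
is the subalgebra of $\bigoplus H^q(X,\Lambda^pT_X)$ generated by the $x_s$. It is graded, with $\deg x_s=|s|$. The Poincar\'e pairing is nondegenerate on $R$ by Proposition \ref{pr:hodge}. Thus every nonzero graded ideal of $R$ contains the line $R_n=H^n(X,\Lambda^nT_X)$.

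By (\ref{eq:key}), $\hat\mu$ maps $(\hbar\p_t)^m\Pi(0)$ to $(\hbar\p_t)^m\bI(0)\in E'_0$. So it induces a linear map $R\to E'_0/\hbar E'_0=\Ha$. By Proposition \ref{pr:alg}, applied on both sides, this map sends $\prod x_s^{m_s}$ to $\prod(x'_s)^{m_s}$. It is therefore a homomorphism of graded algebras, and it is surjective by Proposition \ref{pr:A}.

The space $\Ha$ is nonzero in degree $n$. Hence the kernel does not contain $R_n$, and so it is zero. Thus $\dim\Hr=\dim\Ha$ and the surjection $\mu$ is bijective. The equality of lattices follows from Nakayama's lemma.
\end{proof}

\subsection{Weight filtration}

Define a filtration on $\Hr$ by
\[
W^{\rm res}_p=\mu^{-1}\bigl(\text{classes of degree}\ \ge n-p\bigr).
\]
It is flat in $a$.

Let $\xi=\sum\xi_\rho D_\rho$, $\xi_\rho\in\Z$, be ample. Consider the degeneration $a_\rho=b_\rho\varepsilon^{\xi_\rho}$, $\varepsilon\to0$, with $b$ general. Its \emph{limiting weight filtration} on $H^m(X)$ is the weight filtration of the logarithm of the unipotent part of the monodromy, centred at $m$, with indices divided by two.

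We say that $Y$ satisfies the \emph{hard Lefschetz condition} if $\age(w)=\age(\hat w)$ whenever $Y_w\neq\emptyset$. This holds when $Y$ is a manifold. The relevance of this condition to opposite filtrations was observed in \cite{cit}.

\begin{prp}\label{pr:W}
The filtration $W^{\rm res}$ is complementary to the Hodge filtration and isotropic. If $Y$ satisfies the hard Lefschetz condition, it is the limiting weight filtration on $\Hr$.
\end{prp}
\begin{proof}
By definition $\hat\mu$ identifies $\sum\hbar^{n-p-1}W^{\rm res}_p[\hbar^{-1}]$ with $\cH'_-$. As $E'_0$ is complementary to $\cH'_-$, the first assertion follows from Proposition \ref{pr:iso}.

Transport the Poincar\'e pairing of $X$ by $\mu$ to a bilinear form $\mathsf Q$ on $\Ha$. It is constant on the regular part of the universal cover of $\cU$, which is connected. A turn of $a_\rho$ around zero fixes $\omega_c$, and acts on $I_c$ by the operator equal to $\exp 2\pi i(D_\rho-w_\rho)$ on the sector $w$.

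So $\mathsf Q$ is invariant under these operators, and hence under their semisimple and unipotent parts. It follows that $\mathsf Q$ pairs the sector $w$ only with the sector $\hat w$, and that each $D_\rho$ is skew-adjoint. For homogeneous $x,x'\in H^*(P)$ we get, omitting $\iota^*$,
\[
\mathsf Q(x\mathbf 1_w,\,x'\mathbf 1_{\hat w})=\pm\mathsf Q(xx'\mathbf 1_w,\,\mathbf 1_{\hat w}).
\]
If the degrees of the two arguments add up to more than $n$, then $\deg xx'>\dim Y_w$, and this vanishes.

On the other hand $\mathsf Q(I_s,I_{s'})=0$ when $|s|+|s'|<n$, by Proposition \ref{pr:hodge}. Remove the factor $a^D$, which preserves $\mathsf Q$, and the monomials in (\ref{eq:lead}). Letting all $a^d$ tend to zero, we find that $\mathsf Q$ vanishes on classes whose degrees add up to less than $n$. Thus $\mathsf Q$ pairs degree $i$ only with degree $n-i$, and $W^{\rm res}$ is isotropic.

Finally, the logarithm of the unipotent monodromy of the degeneration is a multiple of multiplication by $\xi$. The ambient part of $H^*(Y_w)$ satisfies the hard Lefschetz theorem for $\xi$. Injectivity is inherited from $Y_w$, and the dimensions agree by Proposition \ref{pr:amb}. In the Chen--Ruan grading this Lefschetz module is centred at
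\[
\age(w)+\tfrac12\dim Y_w=\tfrac12\bigl(n+\age(w)-\age(\hat w)\bigr).
\]
If all the centres equal $n/2$, the weight filtration of $\xi$ is the filtration by degree.
\end{proof}

\subsection{Ambient invariants}

Let $W$ be the direct sum of $W^{\rm res}$ and any complementary isotropic filtration on $\Hr^\perp$. The conjugate Hodge filtration is one choice. Use $\mu$ to identify $\Gr\,W^{\rm res}\subset\Gr\,W$ with $\Ha$.

\begin{thm}\label{th:amb}
For every Batyrev--Borisov pair as in section \ref{s:bb} and every regular $a\in\cU$,
\[
J^W(\tau)=\hat\mu^{-1}J_Y(\tau(a)+\tau),\qquad \tau\in\Ha .
\]
The subspace $\Ha$ is a Frobenius submanifold of $\cM^W(X_a)$. On it
\[
A_{\alpha\beta}^\delta(\tau)=C_{\alpha\beta}^\delta(\tau(a)+\tau),
\]
and the metric is a nonzero constant multiple of the orbifold Poincar\'e pairing of $Y$.
\end{thm}
\begin{proof}
The map $\hat\mu^{-1}$ identifies $\Ha((\hbar))$ with the subspace $\Hr((\hbar))\subset\cH$. It identifies $\cH'_-$ with the intersection of this subspace with $\cH_-$.

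By (\ref{eq:key}), Theorem \ref{th:res} and Proposition \ref{pr:A}, the series $\Pi/f(a)$ is carried both by $J^W$ and by $\hat\mu^{-1}J'$, and the $x'_s$ span $\Ha$. Proposition \ref{pr:comp} gives the two formulas and the closedness under the product.

Both metrics on $\Ha$ are constant, nondegenerate and invariant under the product. Both pair degree $i$ with degree $n-i$. Each is therefore determined by the linear form $x\mapsto(1,x)$ on the degree $n$ part, which is one-dimensional. So they are proportional.
\end{proof}

The constant is removed by rescaling $\Omega$, and we do so from now on.

\subsection{The whole collection of invariants}

Suppose now that $X$ is a manifold. The duality of string-theoretic Hodge numbers \cite{bb2}, and their identification with orbifold Hodge numbers \cite{y}, give
\begin{equation}\label{eq:hpq}
\dim H^q(X,\Lambda^pT_X)=h^{n-p,q}(X)=h^{p,q}_{\rm CR}(Y).
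\end{equation}
The subspaces $\Gr_F\Hr$ and $\Ha$ of the two sides have the same graded dimensions. Hence so do their orthogonal complements. In particular the following conditions are equivalent:
\begin{enumerate}
\item[(i)] all classes of $\HCR^*(Y)$ orthogonal to $\Ha$ have the middle degree;
\item[(ii)] $\Hr^\perp$ is spanned by classes of types $(q,q)$.
\end{enumerate}
Under (ii) there is only one complementary filtration on $\Hr^\perp$, so $W$ is uniquely determined.

\begin{thm}\label{th:full}
Let $X$ be smooth and let (i) or (ii) hold. Then the identification of Theorem \ref{th:amb} extends to a linear isomorphism
\[
\HCR^*(Y)\simeq\Gr\,W
\]
which is an isomorphism between the big quantum cohomology of $Y$ at $\tau(a)$ and the Frobenius manifold $\cM^W(X_a)$.

If $Y$ is a manifold, or satisfies the hard Lefschetz condition, then $W$ is the limiting weight filtration on all of $H^*(X)$.
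\end{thm}
\begin{proof}
On either side write a point as $\tau+\eta$, with $\tau\in\Ha$ and $\eta$ in the orthogonal complement. The two complements have the same dimension and the same parity, and lie in degree $n/2$. Each carries a nondegenerate supersymmetric form. Choose an isometry between them.

We show that on both sides the potential, modulo terms of order at most two, is
\begin{equation}\label{eq:pot}
\Phi(\tau)+\tfrac12\,\tau^0(\eta,\eta),
\end{equation}
with the usual sign convention for odd variables. Here $\Phi$ is the restriction of the potential to $\Ha$, which is the same on both sides by Theorem \ref{th:amb}.

At the points of $\Ha$ the product of two ambient vectors is ambient. So there are no terms linear in $\eta$.

The Taylor coefficients on both sides satisfy (\ref{eq:deg}); for $Y$ this is the dimension formula. Every element of a homogeneous basis, other than the unit, has degree at least $1$. Two insertions from the complement contribute $n-2>n-3$ to the left side of (\ref{eq:deg}). Thus a nonzero coefficient with at least two such insertions must contain the unit. The coefficients containing the unit are given by the metric. This proves (\ref{eq:pot}).

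For the last assertion, note that $\Hr^\perp$ is a polarized rational variation with a single Hodge type in each degree. Its monodromy is finite. Its limiting weight filtration is therefore trivial in each degree, and equals $W$. On $\Hr$ we apply Proposition \ref{pr:W}.
\end{proof}

\begin{rem}
The argument for (\ref{eq:pot}) on $Y$ does not use the smoothness of $X$. So under (i), the generalized periods of $X$ determine all rational Gromov--Witten invariants of $Y$ even when $X$ is an orbifold.
\end{rem}

\subsection{Examples}

\begin{cor}\label{cor:ample}
Barannikov's conjecture holds in each of the following cases.
\begin{enumerate}
\item $P$ is smooth, the $L_j$ are ample, and $X$ is smooth.
\item $Z$ is smooth, the $M_j$ are ample, and $Y$ is a manifold or satisfies the hard Lefschetz condition.
\end{enumerate}
In the second case the isomorphism of Theorem \ref{th:full} holds for every $Y$, with the filtration $W$ defined above.
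\end{cor}
\begin{proof}
In the first case (i) follows from the Lefschetz theorems.

In the second case we check (ii). The complement $U=Z\setminus\bigcup X_j$ is affine, so $H^{n+r}(U)$ is spanned by regular top forms. Hence $\Hr$ is the image of the residue on the whole of $H^{n+r}(U)$.

Take the residues along $X_1,\dots,X_r$ in turn. The first $r-1$ of them are surjective, because $X_1\cap\dots\cap X_i\setminus\bigcup_{j>i+1}X_j$ is affine for $i+1<r$. The image of the last is the kernel of the Gysin map from $X$ to $X_1\cap\dots\cap X_{r-1}$. By the Lefschetz theorems $\Hr^\perp$ is then the image of $H^*(Z)$, which is spanned by classes of types $(q,q)$.
\end{proof}

For $P=\Prj^{n+r}$ the first case is the theorem of \cite{b1}. The second case exchanges the roles of the two varieties.

\begin{cor}\label{cor:wps}
Let $k\ge2$ and $m\ge3$. Let $Y$ be a general hypersurface of degree $2k+2m$ in $\Prj(1^{2k},2^m)$. Then $Y$ has a smooth mirror $X$, and its big orbifold quantum cohomology is isomorphic to $\cM^W(X)$, with $W$ the limiting weight filtration.
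\end{cor}
\begin{proof}
Here $n=2k+m-2$. There is one twisted sector, of age $k\geq2$. So the fan of the weighted projective space uses all nonzero lattice points of $\nabla$, and the hard Lefschetz condition holds.

The twisted sector of $Y$ is a hypersurface of dimension $m-2$ in a projective space. Its primitive classes have real degree $m-2+2k=n$ in $\HCR^*(Y)$. The non-ambient classes of the untwisted sector also have real degree $n$. Thus (i) holds.

The polar polytope of $\nabla$ is the $(k+m)$-th dilate of the polytope of monomials of weighted degree $2$. The latter is an iterated lattice pyramid over twice the standard simplex of dimension $2k-1$. Regular unimodular triangulations pass to pyramids and to dilates \cite[\S4]{hpps}, so the polar polytope has one. The cones over its boundary simplices form a smooth projective fan. Hence $Z$ and $X$ can be taken smooth, and Theorem \ref{th:full} applies.
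\end{proof}

In these examples $H^1(X,T_X)$ is a line, while $H^k(X,\Lambda^kT_X)$ has dimension two and lies below the middle degree. The extended moduli space thus has directions which are neither generated by the classical deformations nor of the middle degree. The periods in these directions are supplied by Theorem \ref{th:res}.

\begin{rem}
The hard Lefschetz condition cannot simply be omitted from Proposition \ref{pr:W}. Let $Y$ be a hypersurface of degree $12$ in $\Prj(1^6,3^2)$, so that $n=6$. As above it has a smooth mirror $X$.

The space $\Ha$ is spanned by the powers of the hyperplane class and by the units of two zero-dimensional sectors, of ages $2$ and $4$. So $\Hr$ has Hodge numbers $(1,1,2,1,2,1,1)$. The logarithm of the monodromy has Jordan blocks of sizes $7,1,1$. The graded pieces of the weight filtration therefore have dimensions $(1,1,1,3,1,1,1)$.

Thus the limiting weight filtration is not complementary to the Hodge filtration, although the monodromy has a Jordan block of the maximal size. Theorem \ref{th:amb} remains valid with $W^{\rm res}$.
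\end{rem}

\begin{rem}
When (i) fails, as it does in the last example, Theorem \ref{th:amb} identifies only a proper Frobenius submanifold. The remaining directions on $X$ are not produced by sections of the bundles $M^k$, and the remaining insertions on $Y$ are not reached by the series (\ref{eq:bigI}). We have not compared the two potentials in those directions.
\end{rem}

\end{document}
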